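\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAs}{Theorem A*}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathbf W}
\newcommand{\bW}{\overline{\mathbf W}}
\newcommand{\fW}{\widehat{\mathbf W}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\hocolim}{hocolim}
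\DeclareMathOperator*{\holim}{holim}

\title[Hypersurfaces and handlebodies of arbitrary index]{Stable Moduli Spaces of Hypersurfaces and of Handlebodies of Arbitrary Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the stable homology of the moduli space of handlebodies $(S^p\times D^q)^{\natural g}$ for all $3\le p\le q-2$. It is the homology of $Q_0BO(p+q)\langle p\rangle_+$. The corresponding statement was known for $q=p+1$, that is, in odd dimensions and for the middle index. We deduce the result from a Madsen--Weiss theorem in codimension one, which computes the stable homology of spaces of Heegaard hypersurfaces in compact manifolds of dimension at least $7$. The main tool is a parametrized form of handle subtraction that works down to codimension three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

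\section{Introduction}

\subsection{Motivation}
Write $V^{p,q}_g=(S^p\times D^q)^{\natural g}$. Botvinnik and Perlmutter \cite{BP} computed the stable homology of the diffeomorphism groups of $V_g^{n,n+1}$ for $n\ge4$. Their key step is a parametrized version of the $\pi$--$\pi$ theorem. When the boundary of a manifold is free to move, relative homotopy groups can be killed by \emph{subtracting} handles, and intersections between the subtracted disks can be pushed off the boundary. Lobo Fernandes \cite{LF} extended their theorem to a general class of $(2n+1)$-dimensional triads with $n\ge3$, again stabilized by $S^n\times D^{n+1}$. Results of this kind have become a basic input to pseudoisotopy theory, see \cite{Kr}.

These theorems concern odd dimensions and handles of the middle index. As far as we know, the stable homology has not been determined for any other family $V_g^{p,q}$ with $p\ge3$, and in particular for none of even dimension. Perlmutter \cite{P} proved homological stability when $p$ and $q$ are not too far apart. Waldhausen \cite{Wald} studied related spaces in the limit where index and dimension tend to infinity.

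There is a second gap in the theory. Cantero and Randal-Williams \cite{CRW} extended the Madsen--Weiss theorem \cite{MW} to surfaces embedded in a fixed simply connected manifold, in codimension at least three. One would like such a theorem for hypersurfaces. In this paper we use handle subtraction to treat both problems.

\subsection{Main Theorem}
Put $d=p+q$. We write $\Diff(V_g^{p,q},D^{d-1})$ for the group of diffeomorphisms fixing a neighborhood of a disk in the boundary, and $BO(d)\langle p\rangle$ for the $p$-connected cover of $BO(d)$. Boundary connected sum with $S^p\times D^q$ gives a direct system in $g$.

\begin{thmA}
Let $3\le p\le q-2$. There is a map
$$\hocolim_{g\to\infty}\BDiff(V_g^{p,q},D^{d-1})\longrightarrow Q_0BO(d)\langle p\rangle_+$$
which is an isomorphism on integral homology.
\end{thmA}

Together with \cite{BP,LF}, this covers all $3\le p<q$. There is no metastable restriction: $p$ may be $3$ and $q$ arbitrarily large.

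\begin{corB}
Let $3\le p\le q-2$. The ring $\varprojlim_g H^*(\BDiff(V_g^{p,q},D^{d-1});\Q)$ is polynomial. It has one generator of degree $|c|$ for each monomial $c\neq1$ in the Pontryagin classes $p_i$ with $p/4<i<d/2$ and, if $d$ is even, the Euler class.
\end{corB}

\begin{remark}
We compute only the limit $g\to\infty$ and prove no new stability range. The hypothesis $p\ge3$ enters through Theorem \ref{thm:disjunction}, which we apply to disks of codimension $p$. We make no claim for $p\le2$ or for $q\le p$.
\end{remark}

\subsection{Spaces of hypersurfaces}\label{sec:hyp}
Let $N$ be a compact connected $d$-manifold with collared boundary. Let $f_0:\partial N\to\R$ be a smooth function which has $0$ as a regular value and vanishes at a chosen point $y$. We call $N$ with these data \emph{admissible}. Extend $f_0$ constantly along the collar lines. All functions $f$ on $N$ will agree with $f_0$ to infinite order along $\partial N$, and we write
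$$\Sigma=\{f=0\},\qquad V_-=\{f\le0\},\qquad V_+=\{f\ge0\}.$$

For $a+b=d-1$, let $\mathbf X^{a,b}(N)$ be the space of $f$ such that $0$ is a regular value, $(V_-,\Sigma)$ is $a$-connected and $(V_+,\Sigma)$ is $b$-connected. The functions defining a given co-oriented hypersurface form a convex set. Thus $\mathbf X^{a,b}(N)$ is a model for a space of hypersurfaces, which we call \emph{Heegaard hypersurfaces of type $(a,b)$}.

The stabilization map $T$ adds a collar in which $V_-$ acquires a trivial $b$-handle near $y$. Equivalently, a neighborhood of a small unknotted $a$-disk is removed from $V_-$. Let $\Gamma(N)$ be the space of nowhere zero sections of $\R\oplus T^*N$ with boundary values $(f_0,df_0)$. Adding the same collar is a weak self-equivalence of $\Gamma(N)$.

\begin{thmC}
Let $a,b\ge3$ and let $N$ be admissible of dimension $a+b+1$. Then $f\mapsto(f,df)$ induces an integral homology isomorphism
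$$\hocolim\big(\mathbf X^{a,b}(N)\xrightarrow{T}\mathbf X^{a,b}(N)\xrightarrow{T}\cdots\big)\longrightarrow\Gamma(N).$$
\end{thmC}

Nothing is assumed about the fundamental group or the orientability of $N$. Taking $N=D^d$ and restricting to a path component gives the following.

\begin{corD}
Let $a,b\ge3$ and $d=a+b+1$. Let $\mathbf U_g$ be the space of hypersurfaces in $D^d$, bounded by the equator, which are isotopic to the standardly embedded punctured $(S^a\times S^b)^{\#g}$. Then $\varinjlim_gH_*(\mathbf U_g;\Z)\cong H_*(\Omega^d_0S^d;\Z)$.
\end{corD}

\subsection{Tangential structures}
Let $\theta:B\to BO(d)$ be a fibration. We write $\BDiff_\theta(V_g^{p,q},D^{d-1})$ for the homotopy quotient by the diffeomorphism group of the space of $\theta$-structures prescribed on $D^{d-1}$. To stabilize, we give $S^p\times D^q$ the structure induced by its standard embedding in a disk.

\begin{thmAs}
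Let $3\le p\le q-2$ and let $B$ be $p$-connected. There is a map
$$\hocolim_{g\to\infty}\BDiff_\theta(V_g^{p,q},D^{d-1})\longrightarrow Q_0B_+$$
which is an isomorphism on integral homology.
\end{thmAs}

\subsection{Nodal hypersurfaces and outline of the proof}
Following Madsen and Weiss \cite{MW}, we allow Morse singularities. In Section \ref{sec:nodal} we define spaces $\W^{a,b}(N)$ of singular hypersurfaces for $a+b\le d-1$. The two sides are relatively $a$- and $b$-connected, and the indices of the singularities lie in an interval that shrinks as $a$ and $b$ grow. When $a+b=d-1$ the interval is empty and $\W^{a,b}=\mathbf X^{a,b}$. There are formal analogues $\fW^{a,b}(N)$, defined without any connectivity condition.

\begin{thmE}
Let $d\ge7$, $2\le a,b\le d-4$ and $a+b\le d-2$. Then $\W^{a,b}(N)\to\fW^{a,b}(N)$ is a homology isomorphism for every admissible $N$.
\end{thmE}

For $a=b=-1$ the corresponding statement is an $h$-principle. We raise $a$ or $b$ by one in two steps. First we improve the connectivity by subtracting handles. Then we remove the singularities of the extreme index by a homological argument. The last of these steps requires inverting $T$, and gives Theorem C.

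Both steps need families of disjoint disks. In \cite{BP} one disk is made disjoint from finitely many others by a half Whitney trick, which applies because the intersections have dimension at most one. Our disks may have dimension $d-3$, and we replace that trick by a multirelative statement, Theorem \ref{thm:disjunction}. It is deduced from the disjunction theorems of Goodwillie \cite{G90} and Goodwillie--Klein \cite{GK}. The freedom of the boundary turns the disks into concordance embeddings, for which the estimates depend only on the codimension. The theorem says that the spaces of surgery data form a hypercover of a point, and this takes the place of the flag complex arguments of \cite{GRW14,BP}.

\subsection{Organization}
Section \ref{sec:nodal} defines the spaces and reduces Theorems C and E to three statements. Section \ref{sec:data} constructs families of surgery data. Sections \ref{sec:surgery} and \ref{sec:remove} carry out the two inductive steps. Section \ref{sec:abstract} deduces Theorems A* and A. The disjunction theorem and the $h$-principle are proved in the appendices.

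\section{Spaces of Nodal Hypersurfaces}\label{sec:nodal}

Throughout, $d\ge7$ and homology has integer coefficients. Every pair counts as $(-1)$-connected. We often use the following consequence of van Kampen's theorem, excision and the relative Hurewicz theorem.
\begin{enumerate}
\item[(P)] If $(Y,Z)$ is $k$-connected, so is any homotopy pushout $(Y\cup_ZZ',Z')$. The converse holds if $Z\to Z'$ is $2$-connected.
\end{enumerate}

\subsection{Nodal functions}
Fix an admissible $N$ and a Riemannian metric. All spaces of sections carry the $C^\infty$ topology.

\begin{defn}
A function $f$ is \emph{nodal} if its critical points on $\Sigma$, the \emph{nodes}, are nondegenerate. A node has \emph{type} $n$ if the Hessian has $n$ positive eigenvalues. We write $\Pi_\pm(f)$ for the pair $(V_\pm,\Sigma)$ with the nodes deleted.

A \emph{formal nodal function} is a triple $(f,\alpha,Q)$ consisting of a function, a $1$-form and a field of symmetric bilinear forms. Its nodes are the points where $f$ and $\alpha$ both vanish. At a node we require that $Q$ is nondegenerate and that $Q^{-1}\nabla\alpha$ has no eigenvalue in $(-\infty,0]$. The type is that of $Q$. Along $\partial N$ the triple agrees to infinite order with $jf_0$, where $jf=(f,df,\nabla df)$.
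\end{defn}

The condition at a node is open and independent of the connection. It is preserved when $\nabla\alpha$ is moved linearly to $Q$. A cut-off argument deforms any compact family to one which is standard on a collar of $\partial N$, and we do this without comment. For the same reason, the choice of extension of $f_0$ to the collar does not affect weak homotopy types.

\begin{defn}
Let $-1\le a,b\le d-4$ and $a+b\le d-1$.
\begin{enumerate}
\item[(a)] $\W^{a,b}(N)$ is the space of nodal functions whose nodes have types $a<n<d-b$, and for which $\Pi_-$ is $a$-connected and $\Pi_+$ is $b$-connected.
\item[(b)] For $a\ge0$, the space $\bW^{a,b}(N)$ is defined in the same way, but nodes of type $a$ are allowed too.
\item[(c)] $\fW^{a,b}(N)$ is the space of formal nodal functions whose nodes have types $a<n<d-b$.
\end{enumerate}
\end{defn}

Thus $\W^{a,b}\subset\bW^{a,b}\subset\W^{a-1,b}$, and $j$ embeds $\W^{a,b}$ in $\fW^{a,b}$. If $a+b=d-1$, then $\W^{a,b}=\mathbf X^{a,b}$ and $\fW^{a,b}\simeq\Gamma$.

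\subsection{The surgery move}\label{sec:move}
Let $\Delta$ be an $n$-disk properly embedded in the pair $\Pi_-(f)$, and put $c=d-n$. Near $\Delta$ choose coordinates $(u,v)\in\R^n\times\R^c$, $|u|\le2$, $|v|\le1$, in which $\Delta=\{|u|\le1,\ v=0\}$ and $f=w\cdot(|u|^2-1)$ with $w>0$. Fix non-negative smooth functions $\psi$ and $\chi$ with $\psi(0)=\chi(0)=1$ such that:
\begin{itemize}
\item $-\frac12<\psi'\le0$, and $\psi=0$ on $[3,\infty)$;
\item $\chi'<0$ wherever $\chi>0$, and $\chi=0$ on $[\frac12,\infty)$.
\end{itemize}
Set
\begin{equation}\label{eq:move}
f^t=w\cdot\big(|u|^2-1+2t\,\psi(|u|^2)\chi(|v|^2)\big),\qquad 0\le t\le1 .
\end{equation}
The bracket is strictly increasing in $|u|^2$. Hence a new node occurs only for $t=\frac12$, at the origin, and it has type $n$. For $t<\frac12$ the hypersurface moves by an isotopy. For $t>\frac12$ a tubular neighborhood $\nu$ of $\Delta$ has been transferred from $V_-$ to $V_+$, and we say that $\Delta$ has been \emph{subtracted}. The formula is $O(c)$-invariant, so it applies to families of disks with nontrivial normal bundles.

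By the Morse lemma, every node of type $n$ and its two resolutions arise in this way up to isotopy. Seen from $V_+$, the reversed path subtracts a $c$-disk.

\begin{lemma}\label{lem:conn}
Let $k\le d-3$.
\begin{enumerate}
\item[(i)] If $\Pi_-(f^{1/2})$ is $k$-connected, so is $\Pi_-(f^0)$. The converse holds if $c\ge3$.
\item[(ii)] If $n\ge k$ and $\Pi_-(f^{1/2})$ is $k$-connected, so is $\Pi_-(f^1)$. The converse holds if $n>k$.
\item[(iii)] Let $c\ge3$ and $\Pi_-(f^0)=(V,S)$. Then $\Pi_-(f^1)$ is $k$-connected if and only if $(V,S\cup\Delta)$ is.
\end{enumerate}
Statements {\rm(i)} and {\rm(ii)} hold for $\Pi_+$ after interchanging $f^0$ with $f^1$ and $n$ with $c$.
\end{lemma}

\begin{proof}
We have $\Pi_-(f^{1/2})\simeq(V\setminus\nu,S\setminus\nu)$. If $n\ge1$, then $(V,S)$ is recovered by attaching the same $c$-cell to both spaces, and then a $(d-1)$-cell to the subspace. If $n=0$, one attaches a $d$-cell to the total space. So (i) follows from (P).

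The pair $\Pi_-(f^1)$ is obtained from $\Pi_-(f^{1/2})$ by adding the frontier $D^n\times S^{c-1}$ of $\nu$ to the subspace. This attaches cells of dimension at least $n$, which gives (ii). Finally, $(V,S\cup\nu)$ is the pushout of $\Pi_-(f^1)$ along the attachment of a $c$-cell, which gives (iii).
\end{proof}

In particular, both resolutions of a node of an element of $\bW^{a,b}$ lie in $\bW^{a,b}$. A small perturbation of a nodal function is isotopic to a resolution of some of its nodes. Hence $\bW^{a,b}$ and $\W^{a,b}$ are open in the space of all functions.

By obstruction theory, two elements of $\Gamma(N)$ have a \emph{relative degree} in $H^d(N,\partial N;\Z^{w_1})=\Z$, and they are homotopic if and only if it vanishes. During \eqref{eq:move}, one critical point of index $d-n$ passes upward through the level $0$. So subtracting an $n$-disk changes the degree by $\pm1$, with a sign that depends only on $n$.

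\subsection{Reduction of Theorems C and E}
The induction starts with the following, proved in Appendix \ref{app:h}.

\begin{theorem}\label{thm:h}
The map $j:\W^{-1,-1}(N)\to\fW^{-1,-1}(N)$ is a weak equivalence.
\end{theorem}

For the inductive step we assume
\begin{equation}\label{eq:range}
0\le a\le d-4,\qquad -1\le b\le d-4,\qquad a+b\le d-1,\qquad b\ge1\ \text{ if }a\ge3 .
\end{equation}

\begin{theorem}\label{thm:surgery}
Under \eqref{eq:range}, the inclusion $\bW^{a,b}(N)\to\W^{a-1,b}(N)$ is a weak equivalence.
\end{theorem}

\begin{theorem}\label{thm:remove}
Assume \eqref{eq:range}, and suppose that $\bW^{a,b}(N)\to\fW^{a-1,b}(N)$ is a homology isomorphism for all admissible $N$. If $a+b\le d-2$, then so is $\W^{a,b}(N)\to\fW^{a,b}(N)$. If $a+b=d-1$, the same holds after inverting $T$.
\end{theorem}

\begin{proof}[Proof of Theorems C and E]
The last two theorems lead from $(a-1,b)$ to $(a,b)$. Replacing $f$ by $-f$ lets us raise $b$ instead. Start at $(-1,-1)$, raise $a$ to $2$, raise $b$ to its final value, and then raise $a$ to its final value. Every step satisfies \eqref{eq:range} or its mirror image, and $a+b=d-1$ can occur only in the last one.
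\end{proof}

\section{Contractibility of Spaces of Surgery Data}\label{sec:data}

\subsection{Half-disks}
Let $A$ be a compact $d$-manifold and $S\subset\partial A$ a compact codimension zero submanifold. We use Wall's theorem on geometrical connectivity \cite{Wall}.
\begin{enumerate}
\item[(W)] If $(A,S)$ is $(n-1)$-connected and $n\le d-3$, then $A$ is obtained from a collar on $S$ by attaching handles of index at least $n$.
\end{enumerate}

A \emph{face} is an $(n-1)$-disk properly embedded in the closure of $\partial A\setminus S$. A \emph{half-disk} on a face is an embedding of $D^n_+$ in $A$ which has a prescribed germ along the flat part of the boundary, maps that part to the face, maps the round part into $S$, and maps the interior to the interior. Homotopies and isotopies fix the flat part and keep the round part in $S$.

For a diagram $E$ that is contravariant in finite sets under inclusion, we call
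$$E(J)\longrightarrow\holim_{I\subsetneq J}E(I)$$
the \emph{matching map} at $J$.

\begin{theorem}\label{thm:disjunction}
Let $(A,S)$ be $(n-1)$-connected, with $1\le n\le d-3$.
\begin{enumerate}
\item[(i)] There is a half-disk on every face.
\item[(ii)] Let $n\ge3$. Given finitely many disjoint faces and a homotopy class of maps of $D^n_+$ on each, the space of disjoint half-disks in these classes is nonempty and path connected.
\item[(iii)] In the situation of {\rm(ii)}, partition the faces into blocks indexed by a set $J$ with $|J|\ge2$. For $I\subset J$, let $E(I)$ be the space of disjoint half-disks in the given classes on the blocks in $I$. Then the matching map at $J$ is $1$-connected.
\end{enumerate}
\end{theorem}

This is proved in Appendix \ref{app:disj}. We apply it to pairs $\Pi_-(f)$. These become compact when small open balls about the nodes are removed, which does not change the weak homotopy type of any space of embeddings considered.

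\subsection{Families of data}
Let $K$ be a finite complex. For each \emph{slot} $s\in\mathbb N$ let $Z_s$ be a Hausdorff space and $E_s\subset K\times Z_s$ an open subset. We call $z$ a \emph{datum at $k$} if $(k,z)\in E_s$. Suppose given an open symmetric relation of \emph{compatibility} between $Z_s$ and $Z_{s'}$ for $s\ne s'$. For finite $J\subset\mathbb N$, let $E_k(J)$ be the space of pairwise compatible data at $k$, one in each slot of $J$. These spaces form a semi-simplicial space whose $m$-simplices are $\coprod_{|J|=m+1}E_k(J)$. We denote its realization by $|E_k|$.

\begin{proposition}\label{prop:data}
Suppose that for each $k\in K$ one of the following holds.
\begin{enumerate}
\item[(GP)] Given finitely many data at $k$, possibly none, some datum at $k$ in a higher slot is compatible with all of them.
\item[(HC)] For every nonempty $J$, the matching map of $E_k$ at $J$ is surjective on path components.
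\end{enumerate}
Then each $|E_k|$ is weakly contractible. Moreover, there are finitely many functions $\mu_s:K\to[0,1]$ with $\max_s\mu_s=1$, and data $z_s(k)$ depending continuously on $k\in\supp\mu_s$, which are pairwise compatible wherever they are defined.
\end{proposition}

\begin{proof}
Under (GP), contractibility is the flag complex theorem \cite[Theorem 6.2]{GRW14}.

Under (HC) we use the usual argument for hypercovers, cf.\ \cite{DI}. Replace $E_k$ by a Reedy fibrant diagram of simplicial sets. Its matching maps are Kan fibrations that are surjective on $\pi_0$, so they are surjective in each simplicial degree. It therefore suffices to treat a diagram of sets with surjective matching maps. Given a finite subcomplex of its realization, choose a vertex $v$ in a slot higher than all those that occur. By induction on dimension, surjectivity provides for each simplex $\sigma$ of the subcomplex a simplex $\sigma*v$ whose faces are $\sigma$ and the cones already chosen. So the subcomplex is null-homotopic.

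The union of the $|E_k|$ is the realization of a degreewise open semi-simplicial subspace of a product with $K$. Its projection to $K$ is thus a Serre microfibration \cite[Proposition 2.8]{GRW18}. A microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma 2.2]{We}, so there is a section. The section involves finitely many slots. It gives a partition of unity $\lambda_s$ and compatible data $z_s$ over $\{\lambda_s>0\}$. Put $\mu_s=\min(1,\max(0,L\lambda_s-1))$ for large $L$.
\end{proof}

In our applications $K$ parametrizes functions $f_k$, and a datum is a set of disks or half-disks in $\Pi_-(f_k)$. To make the condition open in $k$, we record a disk as an embedding in $N$ of a slightly larger disk, each of whose rays crosses $\Sigma_k$ once and transversally. Compatibility means disjointness. Shrinking the protruding collars shows that this does not change the weak homotopy types of the spaces $E_k(J)$.

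\section{Surgery on Hypersurfaces}\label{sec:surgery}

In this section we prove Theorem \ref{thm:surgery}. Assume \eqref{eq:range}.

\begin{lemma}\label{lem:partial}
Let $f\in\W^{a-1,b}$, and apply \eqref{eq:move} to finitely many disjoint $a$-disks in $\Pi_-(f)$, each with its own parameter $t$. The result lies in $\W^{a-1,b}$. If $f\in\bW^{a,b}$, it lies in $\bW^{a,b}$.
\end{lemma}

\begin{proof}
We may treat one disk at a time. The new node has type $a$, which is allowed. Since $d-a\ge3$, Lemma \ref{lem:conn}(i) and (ii) show that $k$-connectivity of $\Pi_-$ is preserved for $k\le a$. Since $d-a>b$, their versions for $\Pi_+$ show that $b$-connectivity of $\Pi_+$ is preserved.
\end{proof}

Call a finite set of disjoint $a$-disks \emph{complete} if subtracting all of them gives an element of $\bW^{a,b}$. This is an open condition. By Lemma \ref{lem:conn}(iii), it holds exactly when $\Pi_-(f)$ becomes $a$-connected after the disks are added to the subspace. In particular it depends only on their homotopy classes.

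\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Let $(f_k)_{k\in K}$ be a family in $\W^{a-1,b}(N)$. We apply Proposition \ref{prop:data} with complete sets of disks as data.

Suppose that $a\le2$. Complete sets exist: take the cores of the $a$-handles provided by (W). Since $2a<d$, condition (GP) holds by general position.

Suppose that $a\ge3$. Both $\Pi_\pm(f_k)$ are $1$-connected, so $\Sigma_k$ minus its nodes is connected. Choose a small ball $B_0$, centred on the hypersurface, inside a collar where all $f_k$ agree. In the half-ball $B_0\cap V_-$ choose infinitely many disjoint parallel half-disks of dimension $a$, and assign infinitely many to each slot. We require each disk of a datum to meet $B_0$ in one of the half-disks of its slot.

Outside $B_0$, such a disk is a half-disk on a fixed face in $\partial B_0$. The pair obtained from $\Pi_-(f_k)$ by deleting $B_0$ is $(a-1)$-connected and has the same $\pi_a$, which is finitely generated over the group ring. So every slot contains a complete set, by Theorem \ref{thm:disjunction}(ii). For $|J|\ge2$, the matching map is a disjoint union of the maps in Theorem \ref{thm:disjunction}(iii), indexed by the choices of faces and homotopy classes. Hence (HC) holds.

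In both cases we obtain functions $\mu_s$ and disjoint complete sets $z_s(k)$. By compactness, the disks have continuously varying disjoint tubular neighborhoods that avoid the nodes. For $0\le t\le1$, apply \eqref{eq:move} to the disks of $z_s(k)$ with parameter $t\mu_s(k)$. By Lemma \ref{lem:partial}, this is a homotopy in $\W^{a-1,b}$, and points that start in $\bW^{a,b}$ stay there. At $t=1$ at least one complete set has been subtracted entirely. Applying Lemma \ref{lem:partial} to the other disks shows that the whole family then lies in $\bW^{a,b}$. So all relative homotopy groups vanish.
\end{proof}

\section{Removing the Nodes}\label{sec:remove}

In this section we prove Theorem \ref{thm:remove}, and we assume its hypotheses. To treat both cases together, we let $T$ be the identity if $a+b\le d-2$. Put
$$R_i(N)=H_i\big(\fW^{a,b}(N),\W^{a,b}(N)\big)[T^{-1}].$$
We must show that these groups vanish.

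Let $h(u,v)=|u|^2-|v|^2$ on $\R^a\times\R^{d-a}$. Choose disjoint coordinate balls $B_1,B_2,\dots$ in the interior of $N$. Let $N^{(m)}$ be the complement of the interiors of the first $m$, with boundary condition $h$ on the new spheres. It is admissible.

Let $\beta$ be a bump function near the origin and let $\varepsilon>0$ be small. Filling $B_l$ with $h\pm\varepsilon\beta$ defines maps $\rho_l^\pm$ on $\fW^{a,b}$. By Lemma \ref{lem:conn} they preserve $\W^{a,b}$. The filling $\rho^+_l$ is obtained from $\rho^-_l$ by subtracting an $a$-disk $\Delta_l\subset B_l$. The maps for different $l$ commute with each other, and on homology with $T$.

\subsection{The stratification}

\begin{proposition}\label{prop:onto}
Suppose that $R_e$ vanishes on all admissible manifolds for $e<i$. Then
$$\rho_1^+-\rho_1^-:R_i(N^{(1)})\longrightarrow R_i(N)$$
is surjective.
\end{proposition}

\begin{proof}
Filter $\fW^{a-1,b}(N)$ by the open subsets on which there are at most $m$ nodes of type $a$. Let $\widehat{\mathbf Z}_m$ be the locus with exactly $m$ such nodes, and let $\mathbf Z_m$ be its intersection with $\bW^{a,b}(N)$. Near a point of $\widehat{\mathbf Z}_m$, the $m$ corresponding zeros of $\alpha$ vary smoothly. The values of $f$ at these zeros define a submersion to $\R^m$ that cuts out the stratum, and its restriction to $\bW^{a,b}(N)$ is again a submersion. The Thom isomorphism gives a spectral sequence
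$$E^1_{m,e}=H_e(\widehat{\mathbf Z}_m,\mathbf Z_m;\Z^{\rm sgn})\ \Longrightarrow\ H_{m+e}\big(\fW^{a-1,b}(N),\bW^{a,b}(N)\big)=0,$$
where the coefficients are twisted by the sign of the permutation of the nodes.

Let $\Lambda_m$ be the space of configurations of $m$ interior points of $N$, each with a nondegenerate symmetric form of type $a$ on its tangent space. It is connected. Both strata are fibre bundles over $\Lambda_m$, because compactly supported diffeomorphisms act on them and the action on $\Lambda_m$ has local sections.

We identify the fibres. Take the point of $\Lambda_m$ given by the centres of $B_1,\dots,B_m$ and the Hessian of $h$. A compact family in either fibre can be made equal to $jh$ near the centres, by linear interpolation with a cut-off of small support. This creates no new zeros of $\alpha$. For formal functions the reason is that convex combinations of $\nabla\alpha$ and $Q$ at a node are invertible. For functions it is that $f-h$ vanishes to third order. After expanding radially and multiplying by a positive function, the family is standard on the whole of each $B_l$. So the pair of fibres is weakly equivalent to $\big(\fW^{a,b}(N^{(m)}),\W^{a,b}(N^{(m)})\big)$.

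All of this is compatible with attaching collars, so we may invert $T$. By hypothesis and the Serre spectral sequence, $E^1_{m,e}=0$ for $e<i$, and $R_i(N^{(1)})\to E^1_{1,i}$ is surjective. We have $E^1_{0,i}=R_i(N)$, and the only differential that can hit this group is $d^1$. Hence $d^1$ is surjective. On $R_i(N^{(1)})$ it is the difference of the two ways of pushing a family off the stratum, which is $\pm(\rho^+_1-\rho^-_1)$.
\end{proof}

\subsection{Vanishing of products}
Put $\delta_l=\rho^+_l-T\rho^-_l$. We show that long products of these operators vanish, in the manner of the Lusternik--Schnirelmann bound on cup length.

\begin{lemma}\label{lem:cover}
Let a finite complex $K$ be the union of subcomplexes $U_1,\dots,U_m$. Put
$$K'=\{(k,t)\in K\times[0,1]^m:\ t_l\in\{0,1\}\text{ unless }k\in U_l\}.$$
For every cycle $z$ in $K$, the cycle $\sum_{t\in\{0,1\}^m}(-1)^{t_1+\dots+t_m}\,z\times\{t\}$ bounds in $K'$.
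\end{lemma}

\begin{proof}
Let $e$ be the $1$-cell of $[0,1]$. Consider the subcomplex of the cellular chains of $K'$ spanned by the elements $\sigma\times c_1\times\dots\times c_m$, where $c_l=\partial e$, or $c_l=e$ and $\sigma\subset U_l$. Filter it by the dimension of $\sigma$. Each $\sigma$ lies in some $U_l$, so it contributes a tensor product with an acyclic factor $\Z e\to\Z\,\partial e$. Thus the subcomplex is acyclic, and it contains the given cycle.
\end{proof}

Suppose that $\dim K=m-1$, and triangulate $K$ finely. Let $U_l$ be the union of the closed stars, in the second barycentric subdivision, of the barycentres of the $(l-1)$-simplices. Then $U_1,\dots,U_m$ cover $K$, and their components are contractible and as small as we wish. We always use such covers.

\begin{proposition}\label{prop:products}
The product $\delta_1\cdots\delta_m$ vanishes on $H_{m-1}(\W^{a,b}(N^{(m)}))$ and on $H_{m-1}(\fW^{a,b}(N^{(m)}))$.
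\end{proposition}

\begin{proof}
Represent a class by a family over a finite complex $K$ of dimension $m-1$. If $a+b=d-1$, choose small disjoint balls $B'_1,\dots,B'_m$ near $y$, centred on the hypersurface and inside a collar where the family is standard. We realize $T\rho_l^-$ by applying $\rho_l^-$ in $B_l$ and subtracting a standard unknotted $a$-disk in $B_l'$.

By Lemma \ref{lem:cover}, it suffices to construct over each $U_l$ a homotopy from $\rho_l^+$ to $T\rho_l^-$, in such a way that the homotopies for different $l$ can be performed simultaneously and independently.

\emph{Formal functions.} Suppose that $a+b\le d-2$. The two fillings of $B_l$ have no nodes and have relative degree $\pm1$. Nodes of type $a+1$ are allowed. We can deform either filling so that it contains a resolution of such a node, and crossing the node changes the degree by whichever sign we choose. So the two fillings are homotopic inside $B_l$.

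Suppose that $a+b=d-1$. Join $B_l$ to $B'_l$ by a tube to form a ball $Y_l$, with the $Y_l$ pairwise disjoint. For each $k$, the two sections over $Y_l$ have relative degree zero, since each arises from $\rho_l^-$ by subtracting one $a$-disk. So they are homotopic relative to $\partial Y_l$. Such homotopies form a fibration over $U_l$, which has a section because the components of $U_l$ are contractible.

\emph{Functions: the data.} Let $(f_k)$ be the family. The set $V_-\cap\partial B_l$ is $D^a\times S^{d-a-1}$. Choose distinct points $v_s\in S^{d-a-1}$. A datum in slot $s$ consists of disjoint $(a+1)$-dimensional half-disks $H_1,\dots,H_m$ in $\Pi_-(f_k)$, with $H_l$ on the face $D^a\times\{v_s\}\subset\partial B_l$. They are required to avoid the balls $B'_l$ if these are present.

The pair $\Pi_-(f_k)$ is $a$-connected, also with those balls deleted, and $a+1\le d-3$. If $a\le1$, then (GP) holds by Theorem \ref{thm:disjunction}(i) and general position. If $a\ge2$, then (HC) holds by Theorem \ref{thm:disjunction}. So Proposition \ref{prop:data} gives locally defined families of half-disks, all disjoint.

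If $a+b=d-1$, we apply Proposition \ref{prop:data} a second time. Now a datum consists of disjoint arcs $\gamma_1,\dots,\gamma_m$ in $\Sigma_k$, where $\gamma_l$ runs from a fixed point of $\partial B_l$ to a fixed point of $\partial B'_l$. The arcs must otherwise avoid the balls, and must avoid all the half-disks defined at $k$. We record an arc by a ribbon transverse to $\Sigma_k$. Two data are compatible if their arcs with different subscripts are disjoint. Here $\Sigma_k$ is connected and the half-disks meet it in codimension at least three, so (GP) holds.

Take the components of $U_l$ so small that each lies in the domain of one set of half-disks and, if needed, one set of arcs. On each component retain only $H_l$ and $\gamma_l$. Let $G_l(k)$ be $B_l\cup H_l$, together with $\gamma_l\cup B_l'$ if present. These sets are disjoint for different $l$.

\emph{Functions: the homotopies.} Fix $k$. After the filling $\rho_l^-$, the half-disk $H_l$ extends radially through $B_l$ to a half-disk whose flat face is $\Delta_l$.

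Suppose that $a+b\le d-2$. After the filling $\rho^+_l$, what remains of this half-disk is a properly embedded $(a+1)$-disk. Subtract it. We have then removed from the filling $\rho_l^-$ a regular neighborhood of the whole half-disk, which changes the hypersurface only by an isotopy. This gives a path from $\rho_l^+$ to $\rho^-_l$ with one node, of type $a+1$.

Suppose that $a+b=d-1$. Isotope $\Delta_l$ across the half-disk to a small unknotted disk, and move that disk along $\gamma_l$ into $B_l'$. This gives a path from $\rho_l^+$ to $T\rho^-_l$ without nodes.

In both cases the path is supported in an arbitrarily thin neighborhood $Y$ of $G_l(k)$. Choose it at one point $k_0$ of each component of $U_l$. The component is contractible, so the isotopy extension theorem gives a family of embeddings $\phi_k$ of $Y$ which are the identity near $B_l$ and $B_l'$, carry $G_l(k_0)$ to $G_l(k)$, and satisfy $\phi_k^{-1}(\Sigma_k)=\Sigma_{k_0}\cap Y$. Then $f_k\circ\phi_k=w_kf_{k_0}$, with $w_k>0$ and $w_k=1$ near the balls. Multiplying by $w_k$ and transporting by $\phi_k$ extends the path over the component. If $Y$ is thin enough, the supports for different $l$ are disjoint, and they avoid the other balls and the nodes of $f_k$.

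It remains to check that the simultaneous homotopies stay in $\W^{a,b}(N)$. When no new node is present, the function is isotopic to one of the fillings of $f_k$, possibly stabilized. New nodes occur only if $a+b\le d-2$, and their type $a+1$ satisfies $a<a+1<d-b$. By the converse in Lemma \ref{lem:conn}(ii), applied on each side, a function with such a node lies in $\W^{a,b}$ if its two resolutions do. Induction on the number of new nodes finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:remove}}
Suppose inductively that $R_e=0$ for all $e<i$ and all admissible manifolds.

We first note that any product of $2i+1$ of the operators $\delta_l$ vanishes on $R_i$. Indeed, by Proposition \ref{prop:products}, the first $i$ factors kill the boundary of a class in $H_{i-1}(\W^{a,b})$. The resulting class therefore comes from $H_i(\fW^{a,b})$, and the other $i+1$ factors kill it.

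On the other hand, Proposition \ref{prop:onto}, applied to $N,N^{(1)},\dots,N^{(2i)}$, shows that
$$\prod_{l=1}^{2i+1}(\rho^+_l-\rho^-_l):R_i(N^{(2i+1)})\longrightarrow R_i(N)$$
is surjective. Modulo the image of $T-1$, this map equals $\delta_1\cdots\delta_{2i+1}=0$. Hence $T-1$ is surjective on $R_i(N)$. If $a+b\le d-2$, then $T-1=0$ and we are done.

Let $a+b=d-1$. The path components of $\Gamma(N)$ give a grading $R_i(N)=\bigoplus_{n\in\Z}R^n$ in which $T$ is an isomorphism of degree one. The homomorphism $\sum x_n\mapsto\sum T^{-n}x_n$ maps onto $R^0$ and vanishes on the image of $T-1$. So $R^0=0$, and therefore $R_i(N)=0$. \qed

\section{From Hypersurfaces to Handlebodies}\label{sec:abstract}

Let $3\le p\le q-2$, and let $\theta:B\to BO(d)$ have $p$-connected source. We obtain Theorem A* from Theorem C by taking a homotopy colimit over the ambient manifold.

\subsection{Ambient manifolds}
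A \emph{based $\theta$-manifold} is a compact $d$-manifold with a disk $D^{d-1}$ in its boundary and a $\theta$-structure that is standard near the disk. The rest of the boundary is called \emph{free}. Let $\Emb^\theta(V,N)$ be the space of embeddings that are the identity near the disk, together with a homotopy of $\theta$-structures relative to the disk. These are the mapping spaces of an $\infty$-category. Let $\mathcal N$ be its full subcategory of $p$-connected manifolds, and put
$$F(V)=\hocolim_{N\in\mathcal N}\Emb^\theta(V,N).$$

\begin{proposition}\label{prop:ambient}
Let $0\le k\le p+1$. Suppose that $V$ is $(k-1)$-connected and is built from a collar on the disk with handles of index at most $k$. Then $F(V)$ is weakly contractible.
\end{proposition}

\begin{proof}
If $k=p+1$, then $V\in\mathcal N$, and $F(V)$ is the classifying space of a category with an initial object. We proceed by downward induction, so let $k\le p$.

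An \emph{attaching datum} is a finite set of $(k+1)$-handles with $\theta$-structure, attached to the free boundary of $V$, which make $V$ $k$-connected. We record the handles by their framed cores, and we call two data compatible if their attaching spheres are disjoint. If $k=p$ we impose one further condition. Fix a disk in the free boundary, and in it infinitely many disjoint parallel $p$-disks, infinitely many for each slot. Each attaching sphere must meet the fixed disk in one of the $p$-disks of its slot.

Let $H(J)$ be the space of compatible attaching data in the slots of $J$. The free boundary maps $k$-connectedly to $V$, we have $2k<d-1$, and $B$ is $k$-connected. So attaching data exist, by surgery below the middle dimension. By general position (GP) holds, and so $|H|$ is weakly contractible.

For $J\neq\emptyset$ and $x\in H(J)$, let $V_x$ be the result of attaching all the handles. It satisfies the hypothesis for $k+1$. Let $H_N(J)$ be the space of pairs consisting of $x\in H(J)$ and an element of $\Emb^\theta(V_x,N)$. The homotopy fibres of $\hocolim_NH_N(J)\to H(J)$ are the spaces $F(V_x)$. By induction,
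$$\hocolim_{N\in\mathcal N}|H_N|\simeq|H|\simeq *.$$

It remains to show that the restriction $|H_N|\to\Emb^\theta(V,N)$ is a weak equivalence. Fix an embedding of $V$, push its free boundary $S$ into the interior of $N$, and let $A$ be the closure of the complement. An embedded handle inherits its $\theta$-structure from $N$. So the homotopy fibre is the realization of the spaces of disjoint data of the following kind: a datum is a set of disjoint framed $(k+1)$-disks in $(A,S)$ whose union with $V$ is $k$-connected.

Such disks exist as maps. Indeed, $N$ is $k$-connected, and null-homotopies can be moved off the $k$-dimensional spine of $V$. If $k<p$, then $2(k+1)<d$ and (GP) holds. If $k=p$, remove the fixed disk from $S$, so that the disks become half-disks on fixed faces. The pair $(A,S)$ is $p$-connected by (P), and $3\le p+1\le d-3$. So (HC) holds by Theorem \ref{thm:disjunction}; adding framings only pulls back the matching maps with $|J|\ge2$. In both cases the homotopy fibre is weakly contractible by Proposition \ref{prop:data}.
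\end{proof}

\subsection{Proof of Theorem A*}
Let $N\in\mathcal N$. Choose a standard boundary condition $f_0$ which is negative exactly on the interior of a smaller concentric disk in $D^{d-1}$, and equals $1$ near the free boundary. Put $\mathbf X(N)=\mathbf X^{q-1,p}(N)$.

\begin{lemma}
A function with regular value $0$ lies in $\mathbf X(N)$ if and only if $V_-$ is diffeomorphic to some $V^{p,q}_g$.
\end{lemma}

\begin{proof}
If $V_-\cong V_g^{p,q}$, then $(V_-,\Sigma)$ is $(q-1)$-connected and $(N,V_-)$ is $p$-connected. By (P), so is $(V_+,\Sigma)$.

Conversely, let $f\in\mathbf X(N)$. By (P) the pair $(N,V_-)$ is $p$-connected, so $V_-$ is $(p-1)$-connected and $\Sigma$ is simply connected. By duality $H^i(V_-)=0$ for $i>p$, so the reduced homology of $V_-$ is free and lies in degree $p$. By \cite{Sm}, $V_-$ is a disk with $p$-handles attached. Since $2p<d$, the attaching spheres form a trivial link, and the framings are determined by the restriction of the tangent bundle to the core spheres. That bundle is trivial because $B$ is $p$-connected.
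\end{proof}

We may require functions to equal $1$, and sections to equal $(1,0)$, near the free boundary. Extension by these constants makes $\mathbf X(N)\to\Gamma(N)$ a natural transformation of functors on $\mathcal N$. It commutes with $T$, which is formed in a collar attached along $D^{d-1}$. By the lemma,
$$\mathbf X(N)\simeq\coprod_g\Emb(V_g^{p,q},N)/\!\!/\Diff(V_g^{p,q},D^{d-1}).$$
Restricting the $\theta$-structure of $N$ maps this space to $\mathcal M=\coprod_g\BDiff_\theta(V_g^{p,q},D^{d-1})$, with homotopy fibres $\Emb^\theta(V^{p,q}_g,N)$. By Proposition \ref{prop:ambient} with $k=p$, we get $\hocolim_N\mathbf X(N)\simeq\mathcal M$. Under this equivalence $T$ is the stabilization map. Put $G=\hocolim_N\Gamma(N)$. Homotopy colimits preserve homology isomorphisms, so Theorem C gives a homology isomorphism
\begin{equation}\label{eq:toG}
\Z\times\hocolim_{g\to\infty}\BDiff_\theta(V_g^{p,q},D^{d-1})\longrightarrow G,
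\end{equation}
in which the factor $\Z$ corresponds to the degree.

To identify $G$, we repeat the argument with balls in place of handlebodies. A fixed null-homotopy of the boundary values on $D^{d-1}$ identifies $\Gamma(N)$ naturally with the space of compactly supported sections of the fibrewise one-point compactification of $TN$ over the interior. Let $C(N)$ be the space of finite sets of disjoint interior $d$-disks, each parametrized up to $O(d)$. It is a model for the configuration space of $N$. By McDuff's theorem \cite{McD}, the natural collapse map $C(N)\to\Gamma(N)$ becomes a homology isomorphism in the limit of adding disks near $D^{d-1}$. Proposition \ref{prop:ambient} with $k=0$ gives
$$\hocolim_{N\in\mathcal N}C(N)\simeq\coprod_nB^n/\!\!/\mathfrak S_n.$$

Let $C_\infty$ be the stabilization of the last space. We have shown that $C_\infty\to G$ is a homology isomorphism. By the Barratt--Priddy--Quillen--Segal theorem \cite{Se} there is also a homology isomorphism $C_\infty\to QB_+$. The components of $QB_+$ are simple spaces, so by obstruction theory this map extends over $G$. The extension is a homology isomorphism. Composing it with \eqref{eq:toG} and restricting to one degree proves Theorem A*. \qed

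\begin{proof}[Proof of Theorem A and Corollary B]
Take $B=BO(d)\langle p\rangle$. The homotopy groups of the fibre of $\theta$ vanish in degrees at least $p$, and $V_g^{p,q}$ is parallelizable and homotopy equivalent to a wedge of $p$-spheres. So its space of $\theta$-structures relative to $D^{d-1}$ is weakly contractible, and Theorem A follows. The ring $H^*(Q_0B_+;\Q)$ is free graded-commutative on $H^{>0}(B;\Q)$, and $H^*(B;\Q)$ is polynomial on the classes listed in Corollary B.
\end{proof}

\appendix

\section{Embeddings and Disjunction}\label{app:disj}

Here we prove Theorem \ref{thm:disjunction}. A cubical diagram is \emph{$k$-cartesian} if the matching map at its initial vertex is $k$-connected. A map of cubes, viewed as a cube of one dimension more, is $k$-cartesian if and only if its cubes of homotopy fibres over all points of the initial vertex of the target are $k$-cartesian \cite[Proposition 1.18]{G92}. We call this the \emph{fibre criterion}.

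We use the following results, in the form recorded in \cite[Section 2]{GKK}. Let $P,Q_1,\dots,Q_r$ be disjoint compact submanifolds of an $m$-manifold $M$, transverse to the boundary. Suppose that they are built from collars on their intersections with $\partial M$ by handles of index at most $e,e_1,\dots,e_r$ respectively, all at most $m-3$. Put $Q_I=\bigcup_{i\in I}Q_i$ and $\sigma=\sum_i(m-e_i-2)$.
\begin{enumerate}
\item[(GK)] If $r\ge1$, the cube $I\mapsto\Emb(P,M\setminus Q_I)$ of embeddings fixed near $P\cap\partial M$ is $(1-e+\sigma)$-cartesian \cite{GK}.
\item[(G)] The cube $I\mapsto\CE(P,M\setminus Q_I)$ of concordance embeddings is $(m-e-2+\sigma)$-cartesian \cite{G90}.
\item[(H)] The space $\CE(P,M)$ is path connected \cite{Hu}.
\end{enumerate}

Let $(A,S)$ be $(n-1)$-connected, and put $c=d-n\ge3$.

\subsection{Exteriors}\label{sec:ext}
Let $Q$ be a union of disjoint half-disks, and let $(A',S')$ be obtained by deleting an open tubular neighborhood of $Q$. Up to homotopy, $(A,S)$ is recovered by attaching to both spaces the same $c$-cell for each half-disk. So $(A',S')$ is $(n-1)$-connected by (P). If $n\ge3$, then $\pi_n(A',S')\cong\pi_n(A,S)$ by excision.

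A regular neighborhood $U$ of $S\cup Q$ is a product $S\times[0,1]$ in which $Q=(Q\cap S)\times[0,1]$. Let $C$ be the closure of $A\setminus U$. The pair formed by $C$ and the frontier of $U$ is homotopy equivalent to $(A',S')$. By (W), $A$ is obtained from $U$ by attaching handles of index at least $n$. Dually, $C$ is built from a collar on $C\cap\partial A$ by handles of index at most $c$.

Half-disks in $A\setminus C$ on the faces of $Q$ are the same as concordance embeddings of $Q\cap S$ in $S$. The free end of the concordance lies in $S$.

\subsection{Proof of (i) and (ii)}
Choose a handle decomposition as in (W). A face has dimension $n-1$, while the belt spheres have dimension at most $c-1$ in level sets of dimension $d-1$. By general position the face flows down to $S$. Its trace is a half-disk, which proves (i).

Now let $n\ge3$. Homotopy classes on a face form a torsor for $\pi_n(A,S)$. By Section \ref{sec:ext} they are unchanged on passing to the exterior of other half-disks. So by isotopy extension and induction, it suffices to prove (ii) for one face. The cores of the $n$-handles generate $\pi_n(A,S)$ over the group ring. Hence every class is realized by band-summing one half-disk with parallel copies of cores.

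Let $P$ and $Q$ be homotopic half-disks on the same face, and form $U$ for $Q$. By general position $P$ misses the cocores of the handles of $(A,U)$ of index greater than $n$. Its intersections with the cocores of the $n$-handles define a chain in the handle complex over the group ring. This chain represents the difference of the classes of $P$ and $Q$, so it is a boundary. Isotoping $P$ across $(n+1)$-handles makes it zero. Since $n,c\ge3$, the Whitney trick then removes the intersections, and $P$ can be isotoped into $U$. There it is a concordance embedding, which is isotopic to $Q$ by (H). \qed

\subsection{Proof of (iii)}
Write $J=\{0,1,\dots,r\}$ and $[r]=\{1,\dots,r\}$. Fix a point $(P,Q_1,\dots,Q_r)$ of $E(J)$; each entry is a union of half-disks. For $I\subset[r]$, let $\mathcal E(I)$ be the space of half-disks on the faces of $P$, in the given classes, which lie in $A\setminus Q_I$. All the spaces $E(I)$ and $\mathcal E(I)$ are connected, by (ii) and Section \ref{sec:ext}. By the fibre criterion, we must show that $\mathcal E$ is $1$-cartesian. We use induction on $r\ge1$.

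Put $Z=\holim_{I\subsetneq[r]}\mathcal E(I)$. The map $Z\to\mathcal E(\emptyset)$ is a composite of pullbacks of the matching maps at the nonempty proper subsets of $[r]$. These are $1$-connected by induction, so $Z$ is connected. It therefore suffices to show that the homotopy fibre $\Phi_{\mathcal E}$ of $\mathcal E([r])\to Z$ over the image of $P$ is connected.

Form $U$ and $C$ for $P\cup Q_1\cup\dots\cup Q_r$. Let $\mathcal C(I)\subset\mathcal E(I)$ consist of the half-disks that avoid $C$. Then
$$\mathcal C(I)\simeq\CE\big(P\cap S,\ S\setminus Q_I\big).$$
By (G), the cube $\mathcal C$ is $(r+1)(c-2)$-cartesian. In particular its homotopy fibre $\Phi_{\mathcal C}$, defined in the same way, is connected.

Consider the $(r+2)$-cube of spaces of disjoint embeddings of the subcollections of $C,P,Q_1,\dots,Q_r$. Here embeddings of $C$ are fixed near $C\cap\partial A$, and half-disks remain in their given classes. Forgetting $C$ maps one half of this cube to the cube $E$. The cube of fibres consists of the spaces of embeddings of $C$ in the complements of the subcollections of $P,Q_1,\dots,Q_r$. Since $c\le d-3$ and $n\le d-3$, (GK) shows that it is $\kappa$-cartesian, where
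$$\kappa=1-c+(r+1)(c-2)=r(c-2)-1\ge0 .$$
As $E(J)$ is connected, the $(r+2)$-cube is $0$-cartesian by the fibre criterion.

Now apply the fibre criterion in the direction that forgets $P$. It shows that the $(r+1)$-cube $\mathcal C\to\mathcal E$ is $0$-cartesian. Hence $\Phi_{\mathcal C}\to\Phi_{\mathcal E}$ is surjective on path components, and $\Phi_{\mathcal E}$ is connected. \qed

\section{An $h$-Principle for Nodal Functions}\label{app:h}

We prove Theorem \ref{thm:h} by a delooping argument of the kind used by Kupers \cite{Ku}. For a compact $d$-manifold $Y$, let $\Psi(Y)$ denote either the space of all nodal functions on $Y$ or the space of all formal ones, with no boundary condition.

\emph{Step 1: free boundary.} Both spaces are spaces of solutions of open, diffeomorphism-invariant differential relations. Suppose that $Y$ has no closed component. By Gromov's theorem \cite[Section 7.2]{EM}, each is then weakly equivalent to the space of sections of its relation.

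For nodal functions, the relation is the bundle of triples $(f,\alpha,Q)$ for which $(f,\alpha)\ne0$ or $Q$ is nondegenerate. For formal ones, it is an open set of $1$-jets of such triples. The second deformation retracts to the first: move $\nabla\alpha$ linearly to $Q$ and the other derivatives to zero. Hence $j$ is a weak equivalence on such $Y$.

Put $N_1=N\cup\partial N\times[0,1]$ and consider the restriction map
$$r:\Psi(N_1)\longrightarrow\Psi(\partial N\times[0,1]).$$
Its fibre over $f_0$ is $\W^{-1,-1}(N)$ or $\fW^{-1,-1}(N)$. Step 1 applies to its source and its target. So it suffices to prove that $r$ is a quasifibration in both cases.

\emph{Step 2: gluing collars.} Let $\xi\in\Psi(\partial N\times[0,1])$, extended a little into $N$. For $t<1$ let $F_t(\xi)\subset\Psi(N_1)$ consist of the elements that equal $\xi$ on $\partial N\times[t,1]$. We claim that all inclusions $F_s(\xi)\subset F_t(\xi)$ are weak equivalences.

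Call $t$ \emph{regular} if $\partial N\times\{t\}$ contains no node and, in the case of functions, is transverse to the zero set. Regular levels are dense. A cut-off argument shows that $\bigcup_{s<t}F_s\to F_t$ is a weak equivalence. So we may assume that $s$ and $t$ are regular, and then that $\xi$ is cylindrical near both.

The inclusion glues on $\xi|_{[s,t]}$, and gluing on its reverse is a homotopy inverse. For functions, this holds because any two nodal functions with the same boundary values are joined by a generic path, which consists of nodal functions. For formal functions, perturb $\xi|_{[s,t]}$ so that it has no nodes. It is then a path of sections with $(f,\alpha)$ nowhere zero, and the reverse path cancels it.

\emph{Step 3: the quasifibration.} Fix $\xi_0$, and a cut-off $\lambda$ which is $0$ on $[0,\frac13]$ and $1$ on $[\frac23,1]$. For $\xi$ in a small neighborhood $O$ of $\xi_0$, the section $\xi+\lambda(\xi_0-\xi)$ is a solution. This replacement defines a map over $O$,
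$$g:r^{-1}(O)\longrightarrow O\times F_{2/3}(\xi_0),$$
which is a weak equivalence on each fibre by Step 2.

The map $r$ is a Serre microfibration, being the restriction of a split linear surjection to an open set. So the fibrewise mapping path space of $g$ is a microfibration over $O\times F_{2/3}(\xi_0)$ with weakly contractible fibres. By \cite[Lemma 2.2]{We}, $g$ is a weak equivalence, and the same holds over every open subset of $O$. Thus $r$ is a quasifibration over all sufficiently small open sets. By the local criterion of Dold and Thom \cite{DT}, it is a quasifibration. \qed

\end{document}
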